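\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\def\N{\mathbb N}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\T{\mathbb T}\def\E{\mathbb E}
\def\cD{\mathcal D}\def\cM{\mathcal M}\def\cS{\mathcal S}\def\cW{\mathcal W}
\def\ba{\mathbf a}\def\bj{\mathbf j}\def\bk{\mathbf k}\def\bu{\mathbf u}\def\bv{\mathbf v}
\def\bx{\mathbf x}\def\by{\mathbf y}\def\bz{\mathbf z}\def\bzero{\mathbf 0}
\def\bdel{{\boldsymbol\delta}}\def\bxi{{\boldsymbol\xi}}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}\def\rd{\,\mathrm d}
\DeclareMathOperator{\den}{den}

\begin{document}

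\title[The Duffin--Schaeffer conjecture on manifolds]
{The Duffin--Schaeffer Conjecture and Multiplicative Approximation on Manifolds in General Position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11J83; 11K60; 42B10}
\keywords{Diophantine approximation on manifolds, Duffin--Schaeffer conjecture, Gallagher's theorem, average Fourier decay}

\begin{abstract}
We prove the Duffin--Schaeffer conjecture for simultaneous approximation on almost every congruent copy of any smooth, non-degenerate manifold of dimension at least two, in arbitrary codimension. On the same copies, both halves of Khintchine's theorem and of Gallagher's multiplicative theorem hold without monotonicity, the former with an asymptotic formula. The exceptional set of copies does not depend on the approximation function. The convergence halves extend to curves, which answers a question of Chow, Srivastava, Technau and Yu for almost every copy of every non-degenerate manifold. We obtain analogous results for arbitrary measures of dimension greater than two. For convergence, dimension greater than one suffices, and this threshold is sharp.
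\end{abstract}
\maketitle

\section{Introduction and Main Results}

\subsection{Introduction}

\subsubsection{Approximation without monotonicity}

Fix $n\ge 2$, let $\psi:\N\to[0,1/2]$, and write $\|\cdot\|$ for the distance to $\Z$. We consider three sets of well-approximable points $\bx\in\R^n$. The set $\cW_n(\psi)$ consists of those $\bx$ for which
\begin{equation}\label{sim}
|qx_i-a_i|<\psi(q)\qquad(1\le i\le n)
\end{equation}
has infinitely many solutions $(q,\ba)\in\N\times\Z^n$. The set $\cW_n'(\psi)$ is defined in the same way, with the requirement that every $a_i$ be coprime to $q$. The set $\cW_n^\times(\psi)$ consists of those $\bx$ for which
\[
\|qx_1\|\cdots\|qx_n\|<\psi(q)
\]
for infinitely many $q$. The corresponding series are
\begin{equation}\label{series}
\sum_{q\ge1}\psi(q)^n,\qquad
\sum_{q\ge1}\Big(\frac{\varphi(q)\psi(q)}{q}\Big)^n,\qquad
\sum_{q\ge1}\psi(q)\Big(\log\frac1{\psi(q)}\Big)^{n-1},
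\end{equation}
where terms with $\psi(q)=0$ are omitted.

Each set is null or conull according as its series converges or diverges. For monotonic $\psi$, the first and third of these statements are the theorems of Khintchine and of Gallagher \cite{Gal62}. For arbitrary $\psi$, the first was proved by Gallagher \cite{Gal65}, and the third very recently by Hauke-Treuer and Ram\'irez \cite{HR}. The second is the $n$-dimensional Duffin--Schaeffer conjecture, proved by Pollington and Vaughan \cite{PV}. The original conjecture \cite{DS}, with $n=1$, was settled by Koukoulopoulos and Maynard \cite{KM20}. Dropping monotonicity allows one, in particular, to confine the denominators to an arbitrary set of integers.

\subsubsection{Diophantine approximation on manifolds}

Let $\cM\subset\R^n$ be a smooth submanifold. Following Kleinbock and Margulis \cite{KM98}, we call a point of $\cM$ \emph{non-degenerate} if the partial derivatives of positive order of a local parametrisation span $\R^n$ there. We call $\cM$ non-degenerate if almost all of its points are.

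For monotonic $\psi$, Khintchine's theorem is known on all non-degenerate manifolds \cite{BDV,VV,Ber,BY,BD}. The convergence half of Gallagher's theorem was obtained for planar curves in \cite{BL}. The general case is due to Chow, Srivastava, Technau and Yu \cite{CSTY}, and independently to Beresnevich, Datta and Yang \cite{BDY}. The divergence half was proved by Chow and Yu \cite{CY} for curved hypersurfaces with $n\ge5$, and by Datta and Jana \cite{DJ} for planar curves.

The literature on arbitrary $\psi$ is much thinner. There are convergence theorems under curvature or rank conditions \cite{DRV,BVVZ,Sim,CY}, for the parabola \cite{Hua20}, and for Diophantine affine subspaces \cite{Hua24}. In \cite[\S1.3]{CSTY}, it is asked whether monotonicity can be removed from the multiplicative convergence theory. We are not aware of a published divergence theorem for arbitrary $\psi$ on a curved manifold of positive codimension.

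\subsection{Main results}

We establish all three dichotomies for manifolds in general position relative to the integer lattice.

\begin{definition}
A Borel measure on $\R^n$ is \emph{strongly convergent} if, for every $\psi:\N\to[0,1/2]$, each of $\cW_n(\psi)$, $\cW_n'(\psi)$ and $\cW_n^\times(\psi)$ is null whenever the corresponding series in \eqref{series} converges.

It is \emph{strongly divergent} if, for every such $\psi$, each of these sets is conull whenever its series diverges, and moreover
\begin{equation}\label{asymp}
\#\{q\le Q:\max_i\|qx_i\|<\psi(q)\}\sim\sum_{q\le Q}(2\psi(q))^n\qquad(Q\to\infty)
\end{equation}
for almost every $\bx$ whenever the first series diverges.
\end{definition}

A \emph{rigid motion} is a map $g(\bx)=U\bx+\by$ with $U\in\mathrm{SO}(n)$. For a \emph{similarity}, $U$ may be any positive multiple of a rotation. Both groups are equipped with Haar measure.

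\begin{theorem}\label{main}
Let $\cM\subset\R^n$ be a smooth manifold of dimension $2\le d<n$. If $d=2$, assume that $\cM$ is non-degenerate. Then, for almost every rigid motion $g$, the induced Lebesgue measure on $g\cM$ is strongly convergent and strongly divergent.
\end{theorem}

There is no restriction on the codimension. The theorem applies, for instance, to a sphere in $\R^3$ with almost any centre, and to almost every congruent copy of a Veronese surface of any degree.

\begin{theorem}\label{conv}
Let $\cM\subset\R^n$ be a smooth manifold of dimension $1\le d<n$. If $d=1$, assume that $\cM$ is non-degenerate. Then, for almost every rigid motion $g$, the induced Lebesgue measure on $g\cM$ is strongly convergent.
\end{theorem}

Above the critical dimensions, no smoothness is needed. Recall that the $s$-energy of a measure $\mu$ is $\iint|\bx-\bx'|^{-s}\rd\mu(\bx)\rd\mu(\bx')$.

\begin{theorem}\label{fractal}
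Let $\mu$ be a compactly supported Borel probability measure on $\R^n$ with finite $s$-energy.
\begin{enumerate}[(i)]
\item If $s>1$, then $g_*\mu$ is strongly convergent for almost every similarity $g$.
\item If $s>2$, then $g_*\mu$ is strongly divergent for almost every similarity $g$.
\item For each $0<s<1$, there is such a $\mu$ for which $g_*\mu$ is not strongly convergent for any similarity $g$.
\end{enumerate}
\end{theorem}

\begin{rem}
The order of the quantifiers is essential. For one fixed $\psi$, Fubini's theorem transfers the dichotomies from $\R^n$ to almost every translate of any measure. Our theorems provide a single set of motions that serves all $\psi$, so $\psi$ may be chosen after $g$. Part (iii) shows that this can fail for every $g$.
\end{rem}

\subsection{Further remarks and open problems}

The convergence of $\sum\psi(q)(\log q)^{n-1}$ implies that of the third series in \eqref{series}. Theorem \ref{conv} therefore answers the question from \cite{CSTY} affirmatively for almost every congruent copy of each non-degenerate manifold. That question was also posed for affine subspaces satisfying a Diophantine condition, called Hypothesis D there. In this case the answer is negative.

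\begin{proposition}\label{flat}
There exists $\psi:\N\to[0,1/2]$ with $\sum\psi(q)(\log q)^{n-1}<\infty$ such that $\cW_n^\times(\psi)$ contains the hyperplane $x_2=x_1+\sqrt2$.
\end{proposition}

For $n=2$ this line satisfies Hypothesis D, because $\sqrt2$ is badly approximable. The proposition also shows that exceptional motions can occur in Theorems \ref{main} and \ref{conv}.

Our results fall short of the full problem in two ways. They do not decide whether a specified $g$ is exceptional, and they contain no divergence statement for curves.

\begin{question}
Is Lebesgue measure on every non-degenerate manifold strongly divergent? Is this true at least for almost every congruent copy of a non-degenerate curve?
\end{question}

\subsection{Organisation}

After an outline in \S\ref{outline}, we set up our counting functions in \S\ref{setup}. The convergence theory is in \S\ref{secconv} and the divergence theory is in \S\ref{secdiv}. The two counterexamples are constructed in \S\ref{examples}. Two standard facts from harmonic analysis are proved in the appendices.

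\subsection{Notation}

We write $e(x)=e^{2\pi ix}$ and $\T=\R/\Z$, and $|\cdot|$ for the Euclidean norm. The denominator of a rational number $u$ in lowest terms is $\den u$, with $\den 0=1$. The number of prime divisors of $q$ is $\omega(q)$. Given $q,r\in\N$, we always put
\[
q_1=q/\gcd(q,r),\qquad r_1=r/\gcd(q,r).
\]
For functions we write $\hat w(\bxi)=\int w(\bx)e(-\bxi\cdot\bx)\rd\bx$. For measures it is convenient to put $\hat\nu(\bxi)=\int e(\bxi\cdot\bx)\rd\nu(\bx)$.

Implied constants may depend on $n$, on the underlying measure, and on the parameters fixed in \S\ref{parameters}. In almost sure statements they may also depend on $g$. They never depend on the index set $\cS$.

\section{Outline of the proofs}\label{outline}

\subsection{A high-level overview}

We estimate the first two moments of a smoothed counting function by Fourier analysis, in the spirit of the moment transference principles of Chow and Yu \cite{CY}. Hyperbolic regions are decomposed into boxes, as in \cite{CY,CSTY}. For divergence we retain only boxes that are close to cubes; compare \cite{CY,HR}. Averaging a Fourier expansion over positions of a body is a classical device in lattice point problems, which goes back to Kendall \cite{Ken}.

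The difficulty is that there are uncountably many $\psi$. We therefore construct random variables that do not involve $\psi$. Suppose that $\iota$ runs over all pairs consisting of a denominator and a box, and that $\lambda_\iota$ is the volume of the box. Let $I(\iota,\iota')$ be the error in a pair correlation. If
\[
Z=\sum_{\iota,\iota'}\frac{|I(\iota,\iota')|^2}{\lambda_\iota\lambda_{\iota'}}<\infty,
\]
then by Cauchy--Schwarz the total error over \emph{any} set $\cS$ of indices is at most $Z^{1/2}\sum_{\iota\in\cS}\lambda_\iota$.

\subsection{The role of the dimension}

Consider denominators of size $Q$ and cubes of side $1/J$. There are $Q^2$ pairs of denominators, and a typical frequency has size $QJ$. For a $d$-dimensional measure in random position, one therefore expects a contribution of $Q^2(QJ)^{-d}$ to $Z$. This explains the threshold $d=2$, and its independence of $n$.

The prediction is essentially correct for frequencies $q\bu-r\bu'$ with $\bu,\bu'$ linearly independent; see \S\ref{independent}. If $\bu$ and $\bu'$ are parallel, the frequency can be very small, and the sum of squares is too large. These terms have a convolution structure, which we exploit in \S\ref{parallel} using Young's inequality. Coprimality is imposed by sifting with small primes, and the large primes are removed afterwards by a first moment estimate.

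\section{Smooth counting functions}\label{setup}

\subsection{A Fourier hypothesis}

Let $\mu$ be a compactly supported probability measure, and let $\nu=g_*\mu$, where $g(\bx)=U\bx+\by$ is random. All of our sets are $\Z^n$-periodic, so we take $\by$ uniform in $[0,1)^n$ and independent of $U$. For rigid motions, $U$ is Haar distributed in $\mathrm{SO}(n)$. For similarities, we multiply this by an independent scalar, uniform in a fixed interval $[2^l,2^{l+1}]$ with $l\in\Z$. Averaging over $\by$ gives
\begin{equation}\label{orth}
\E\,\hat\nu(\bxi)\overline{\hat\nu(\bxi')}=0\qquad(\bxi,\bxi'\in\Z^n,\ \bxi\ne\bxi').
\end{equation}

\begin{definition}
Let $\sigma\in\{1,2\}$. \emph{Hypothesis} $F(\sigma)$ asserts that $\E|\hat\nu(\bxi)|^2\ll|\bxi|^{-\sigma}$ for non-zero $\bxi\in\Z^n$, and that one of the following holds for some $\alpha\in(0,1/2]$:
\begin{enumerate}[(a)]
\item $|\hat\nu(\bxi)|\ll|\bxi|^{-\alpha}$, uniformly in $g$;
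\item $\E|\hat\nu(\bxi)|^2\ll|\bxi|^{-\sigma-2\alpha}$.
\end{enumerate}
\end{definition}

Note that $F(2)$ implies $F(1)$ with the same $\alpha$. The next lemma is proved in Appendix \ref{appdecay}.

\begin{lemma}\label{decay}
\leavevmode
\begin{enumerate}[(i)]
\item Let $\cM$ be smooth of dimension $1\le d<n$, and let $g$ be a random rigid motion. Let $\mu$ have a smooth density on $\cM$, supported sufficiently close to a point $\bx_0$. Then $\E|\hat\nu(\bxi)|^2\ll|\bxi|^{-d}$. If $\bx_0$ is non-degenerate, then \emph{(a)} also holds.
\item If $\mu$ has finite $s$-energy and $g$ is a random similarity, then $\E|\hat\nu(\bxi)|^2\ll|\bxi|^{-s}$.
\end{enumerate}
\end{lemma}

Thus $F(\sigma)$ holds in case (b) if $d>\sigma$ or $s>\sigma$. It holds in case (a) if $d=\sigma$ and $\bx_0$ is non-degenerate.

Given $\cM$, we fix a countable family of measures as in part (i), which we call \emph{patches}. When non-degeneracy is assumed, we use only non-degenerate points $\bx_0$. We choose the family so that, for almost every $\bx\in\cM$, there are patches with arbitrarily small support and positive density at $\bx$. It suffices to work with one patch at a time.

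\subsection{Choice of parameters}\label{parameters}

With $\alpha$ as in Hypothesis $F(\sigma)$, put
\[
\beta=\frac1{8n},\qquad A=\frac{16(n+2)}{\alpha},\qquad\eta=\frac1{16nA}.
\]
We treat two cases together. In the \emph{plain} case, $W_q=1$ for all $q$. In the \emph{sifted} case, $W_q$ is the product of the primes $p\mid q$ with $p\le\eta\log q$. In both cases
\begin{equation}\label{Wsize}
W_q\le4^{\eta\log q}\le q^{2\eta},
\end{equation}
and we put $\rho_q=\varphi(W_q)/W_q$. In the sifted case,
\begin{equation}\label{large}
\ell_q:=\sum_{p\mid q,\ p\nmid W_q}\frac1p\le\frac{\omega(q)}{\eta\log q}\to0,
\qquad\text{so}\qquad\rho_q\sim\frac{\varphi(q)}q\qquad(q\to\infty).
\end{equation}

Fix $\eps\in\{2^{1/m}-1:m\in\N\}$, and let
\[
\cD=\{(1+\eps)^{-k}:k\in\Z_{\ge0}\}^n.
\]
For $\bdel\in\cD$, put $J=\max_i\delta_i^{-1}$. Then
\begin{equation}\label{summable}
\sum_{\bdel\in\cD}J^{-c}<\infty\qquad(c>0).
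\end{equation}
An \emph{index} is a pair $\iota=(q,\bdel)\in\N\times\cD$. Its \emph{mass} is
\[
\lambda=\lambda_\iota=\rho_q^n\delta_1\cdots\delta_n\le1/J,
\]
and we abbreviate $W=W_q$. For a second index $\iota'=(r,\bdel')$ we write $J'$, $\lambda'$ and $W'$. For a set $\cS$ of indices, put
\[
\Lambda=\Lambda(\cS)=\sum_{\iota\in\cS}\lambda_\iota.
\]

\subsection{Fourier expansion}

The following weights are constructed in Appendix \ref{appweights}.

\begin{lemma}\label{weights}
There are continuous functions $w^\pm:\R^n\to\R$, with compactly supported Fourier transforms, such that $w^\pm(\bx)\ll\prod_i(1+x_i^2)^{-1}$ and
\[
w^-\le1_{(-1,1)^n},\qquad w^+\ge1_{[-1-\eps,1+\eps]^n},\qquad\hat w^\pm(\bzero)=2^n+O_n(\eps).
\]
\end{lemma}

Let $w$ be one of $w^\pm$, and let $C\ge1$ be such that $\hat w(\bxi)=0$ for $|\bxi|>C$. Only countably many choices of parameters arise, so we may impose almost sure statements for all of them at once. Define
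\[
F_\iota(\bx)=\sum_{\substack{\ba\in\Z^n\\ \gcd(a_1\cdots a_n,W)=1}}
w\Big(\frac{qx_1-a_1}{\delta_1},\ldots,\frac{qx_n-a_n}{\delta_n}\Big).
\]
We write $F_\iota^\pm$ when the choice of $w$ matters.

Apply Poisson summation in each residue class modulo $W$. As $W$ is squarefree, the Ramanujan sum modulo $W$ at an integer $j$ has absolute value $\varphi(W)/\varphi(\den(j/W))$. We obtain
\begin{equation}\label{expansion}
F_\iota=\hat w(\bzero)\lambda_\iota+H_\iota,\qquad
H_\iota(\bx)=\sum_{\bzero\ne\bu\in W^{-1}\Z^n}c_\iota(\bu)e(q\bu\cdot\bx),
\end{equation}
where
\begin{equation}\label{coeff}
c_\iota(\bu)\ll\lambda_\iota\gamma(\bu),\qquad
\gamma(\bu):=\prod_{i\le n}\frac1{\varphi(\den u_i)}\le1.
\end{equation}
The coefficient $c_\iota(\bu)$ vanishes unless $|\bu|\le CJ$ and $|u_i|\le C/\delta_i$ for all $i$. Since $W\mid q$, the frequencies $q\bu$ are integer vectors.

\section{The convergence theory}\label{secconv}

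Let $E_\iota$ be the set of $\bx$ for which there exists $\ba\in\Z^n$ with $\gcd(a_1\cdots a_n,W)=1$ and $|qx_i-a_i|\le(1+\eps)\delta_i$ for all $i$. Then $F_\iota^+\ge1_{E_\iota}$.

\begin{lemma}\label{first}
Assume $F(1)$. Almost surely, the following holds for every set $\cS$ of indices with $\Lambda(\cS)<\infty$: $\nu$-almost every $\bx$ lies in only finitely many $E_\iota$ with $\iota\in\cS$.
\end{lemma}

\begin{proof}
Take $w=w^+$ and put $I_\iota=\int H_\iota\rd\nu$. By the Borel--Cantelli lemma, it suffices to show that almost surely
\begin{equation}\label{firstgoal}
\sum_{\iota\in\cS}|I_\iota|\ll\Lambda^{1/2}+\Lambda\qquad\text{for all }\cS.
\end{equation}

Suppose that $q\le J^A$, so that $W^n\le J^{1/8}$ by \eqref{Wsize}. Writing $\bj=W\bu$ and using \eqref{orth}, we have
\[
\E|I_\iota|^2\ll\frac{\lambda^2W}{q}\sum_{\substack{\bj\ne\bzero\\|j_i|\le CW/\delta_i}}\frac1{|\bj|}
\ll\frac{\lambda^2W^n\log(2JW)}{qJ\delta_1\cdots\delta_n}
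\ll\frac{\lambda}{qJ^{1/2}}.
\]
Here we used $|\bj|\ge\max(1,|j_i|)$, for an $i$ with $\delta_i=1/J$. By \eqref{summable}, the sum of $\E|I_\iota|^2/\lambda_\iota$ over all such indices is finite.

Suppose that $q>J^A$. Then $P=JW$ satisfies $P\le q^{2/A}$, so $P^{n+2}\le q^{\alpha/8}$. There are $O(P^n)$ frequencies, each of length at least $q/P$. In case (a), this gives $I_\iota\ll\lambda$, which is acceptable for \eqref{firstgoal}. In case (b), it gives
\[
\E|I_\iota|^2\ll\lambda^2P^{n+2}q^{-1-2\alpha}\le\lambda^2q^{-1-\alpha},
\]
so $\E|I_\iota|^2/\lambda_\iota$ is again summable.

The corresponding sums of $|I_\iota|^2/\lambda_\iota$ are almost surely finite, and they do not involve $\cS$. Cauchy--Schwarz now yields \eqref{firstgoal}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{conv} and \ref{fractal}(i)]
By Lemma \ref{decay}, we may assume $F(1)$. Take $\eps=1$, and fix $g$ as in Lemma \ref{first}, for both the plain and the sifted case.

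For each $q$ with $\psi(q)>0$, let $\iota(q)$ be the index $(q,(\delta,\ldots,\delta))$ with
\begin{equation}\label{cube}
\delta\le\psi(q)<(1+\eps)\delta.
\end{equation}
Applied to these indices, Lemma \ref{first} settles $\cW_n(\psi)$ in the plain case. By \eqref{large}, it settles $\cW'_n(\psi)$ in the sifted case.

For $\cW_n^\times(\psi)$, put $k=\lfloor\log_2(1/\psi(q))\rfloor\ge1$. If $\prod_i\|qx_i\|<\psi(q)$, then there are integers $k_i\ge0$ with sum $\max(k-n,0)$ such that $\|qx_i\|\le2^{-k_i}$ for all $i$. There are $O(k^{n-1})$ such tuples, and each gives an index of mass $O(\psi(q))$. The plain case of Lemma \ref{first} completes the proof.
\end{proof}

\section{The divergence theory}\label{secdiv}

Throughout this section, $n\ge3$ and Hypothesis $F(2)$ holds.

\subsection{A variance estimate}

We call an index \emph{balanced} if $\delta_i\le J^{\beta-1}$ for all $i$. Cubes are balanced, and every balanced index satisfies
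\begin{equation}\label{balanced}
\lambda\le\rho_q^nJ^{1/8-n}\le J^{1/8-n}.
\end{equation}
A balanced index is \emph{admissible} if $q\ge J^{n-1/4}$. By \eqref{summable} and \eqref{balanced},
\begin{equation}\label{negligible}
\text{the balanced, inadmissible indices have finite total mass.}
\end{equation}

A primitive vector $\bk\in\Z^n$ is \emph{planar} if it has at most two non-zero coordinates. We say that $\nu$ is \emph{transverse} if its images in $\T$ under the maps $\bx\mapsto\bk\cdot\bx$, with $\bk$ planar, have uniformly bounded densities.

\begin{theorem}\label{variance}
Put $\kappa=\min(1/n,\alpha/4)$. For almost every $g$ such that $\nu$ is transverse,
\[
\int\Big|\sum_{\iota\in\cS}H_\iota\Big|^2\rd\nu\ll(1+\Lambda(\cS))^{2-\kappa}
\]
uniformly over all finite sets $\cS$ of admissible indices.
\end{theorem}

\subsection{Proof of Theorems \ref{main} and \ref{fractal}(ii) assuming Theorem \ref{variance}}

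We first deal with the large primes. Consider the sifted case, and an index $\iota=(q,(\delta,\ldots,\delta))$ with $1/q\le\delta\le1/2$. Let $p\mid q$ be a prime with $p\nmid W$, and let $1\le i\le n$. Denote by $D_{\iota,p,i}$ the set of $\bx$ for which there exists $\ba\in\Z^n$ with
\[
\gcd(a_1\cdots a_n,W)=1,\qquad p\mid a_i,\qquad\max_l|qx_l-a_l|<\delta.
\]
Let $D_\iota$ be the union of these sets over $p$ and $i$.

\begin{lemma}\label{primes}
Almost surely, every finite set $\cS$ of such indices satisfies
\[
\sum_{\iota\in\cS}\nu(D_\iota)\ll\sum_{\iota\in\cS}\lambda_\iota\ell_q+\Lambda^{1/2}.
\]
\end{lemma}

\begin{proof}
The set $D=D_{\iota,p,i}$ has measure $m=2^n\lambda/p$ in $\T^n$. It has period $pW/q$ in the $i$th coordinate, and period $W/q$ in the others. Parseval's identity in $\by$ gives
\[
\E|\nu(D)-m|^2\ll\sum_{\bxi\ne\bzero}|\hat1_D(\bxi)|^2|\bxi|^{-2}.
\]
Frequencies off the $i$th axis have length at least $q/W$, and contribute $O(mW^2/q^2)$. Those on the axis are multiples of $q/(pW)$, and contribute $O(m^2p^2W^2/q^2)$. Both bounds are $O(\lambda q^{-3/2})$.

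Hence $R_\iota=\sum_{p,i}|\nu(D_{\iota,p,i})-2^n\lambda/p|$ satisfies $\E R_\iota^2\ll\lambda q^{-3/2}\log^2(2q)$. There are $O(\log2q)$ values of $\delta$ for each $q$, so $\sum_\iota R_\iota^2/\lambda_\iota$ is almost surely finite. The lemma follows by Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{fractal}(ii)]
Strong convergence has already been proved. In both theorems $n\ge3$, since finite $s$-energy forces $s<n$. Lemma \ref{decay} supplies $F(2)$.

\smallskip
\emph{Transversality.} In case (b), Minkowski's inequality gives
\[
\E\Big(\sum_{h\ne0}|\hat\nu(h\bk)|\Big)^2\ll|\bk|^{-2-2\alpha}.
\]
This is summable over planar $\bk$. So, almost surely, the sums $\sum_h|\hat\nu(h\bk)|$ are uniformly bounded for planar $\bk$, and $\nu$ is transverse.

The remaining case is that of a non-degenerate surface. Fix $\bx\in\cM$. For almost every $U$, the projection to each two-dimensional coordinate plane is injective on $U(T_\bx\cM)$. By Fubini's theorem, for almost every $g$ this holds at almost every $\bx$. For any patch supported close enough to such an $\bx$, the projections of $\nu$ to the coordinate planes have bounded, compactly supported densities. Such a $\nu$ is transverse.

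We may therefore fix $g$ such that the conclusions of Theorem \ref{variance} and Lemmas \ref{first} and \ref{primes} hold for all choices of parameters. Now let $\psi$ be arbitrary.

\smallskip
\emph{The asymptotic formula.} Suppose that $\sum\psi(q)^n=\infty$, and work in the plain case. Let $N(\bx,Q)$ be the left-hand side of \eqref{asymp}. Define $\iota(q)$ by \eqref{cube}, and let $\cS_Q$ consist of the admissible $\iota(q)$ with $q\le Q$. By \eqref{negligible}, the mass $\Lambda_Q=\Lambda(\cS_Q)$ satisfies
\[
\Lambda_Q\le\sum_{q\le Q}\psi(q)^n\le(1+\eps)^n\Lambda_Q+O(1).
\]
By \eqref{negligible} and Lemma \ref{first}, for almost every $\bx$ we have
\[
\sum_{\iota\in\cS_Q}F_\iota^-(\bx)\le N(\bx,Q)\le\sum_{\iota\in\cS_Q}F_\iota^+(\bx)+O_\bx(1).
\]
Let $Q_k$ be least with $\Lambda_{Q_k}\ge k^{2/\kappa}$. Theorem \ref{variance} gives
\[
\sum_{k\ge1}\int\Big|\frac1{\Lambda_{Q_k}}\sum_{\iota\in\cS_{Q_k}}F_\iota^\pm-\hat w^\pm(\bzero)\Big|^2\rd\nu<\infty,
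\]
so the integrand tends to zero almost everywhere. Also, $N$ is non-decreasing in $Q$, and $\Lambda_{Q_{k+1}}/\Lambda_{Q_k}\to1$. Thus, almost everywhere, all limit points of $N(\bx,Q)/\Lambda_Q$ are $2^n+O_n(\eps)$. Letting $\eps\to0$ proves \eqref{asymp}. In particular, $\cW_n(\psi)$ is conull.

For the rest of the proof, fix $\eps$ so small that $\hat w^-(\bzero)>0$.

\smallskip
\emph{Reduced fractions.} Suppose that the second series in \eqref{series} diverges. Define $\cS_Q$ as above, but in the sifted case. Then $\Lambda_Q\to\infty$. Let $N'(\bx,Q)$ count the $q\le Q$ for which \eqref{sim} has a solution with every $a_i$ coprime to $q$. As $\delta\le1/2$, at most one $\ba$ is relevant for each $q$, so
\[
N'(\bx,Q)\ge\sum_{\iota\in\cS_Q}F_\iota^-(\bx)-\sum_{\iota\in\cS_Q}1_{D_\iota}(\bx).
\]
Divide by $\Lambda_Q$. The first sum then tends to $\hat w^-(\bzero)$ in $L^2(\nu)$, by Theorem \ref{variance}. The second tends to zero in $L^1(\nu)$, by Lemma \ref{primes} and \eqref{large}. Since $N'$ is non-decreasing in $Q$, it tends to infinity almost everywhere.

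\smallskip
\emph{Multiplicative approximation.} Suppose that the third series diverges, and work in the plain case. For $\psi(q)>0$, put $k=\lceil n^{-1}\log_2(1/\psi(q))\rceil$. Consider the indices $(q,(2^{-k_1},\ldots,2^{-k_n}))$, where the integers $k_i$ satisfy
\[
k_1+\cdots+k_n=nk,\qquad|k_i-k|\le\beta k/2.
\]
These indices are balanced. There are $\gg k^{n-1}$ of them, and each has mass in $(2^{-n}\psi(q),\psi(q)]$.

Let $\cS_Q$ consist of the admissible ones with $q\le Q$. Then $\Lambda(\cS_Q)\to\infty$ by \eqref{negligible}, so $\sum_{\iota\in\cS_Q}F_\iota^-\to\infty$ in measure by Theorem \ref{variance}. Hence, for almost every $\bx$, infinitely many of these indices satisfy $\|qx_i\|<2^{-k_i}$ for all $i$. Each $q$ carries only finitely many indices, so $\bx\in\cW_n^\times(\psi)$.
\end{proof}

\subsection{Decomposing the variance}

It remains to prove Theorem \ref{variance}. Let $\cS$ be a finite set of admissible indices, and put $H=\sum_{\iota\in\cS}H_\iota$. Below, $\bk$ runs over primitive integer vectors up to sign. Let $G_\bk$ be the part of the trigonometric polynomial $H$ with frequencies in $\Z\bk$. Then
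\begin{equation}\label{split}
\int|H|^2\rd\nu=\sum_\bk\int|G_\bk|^2\rd\nu+\sum_{\iota,\iota'\in\cS}I(\iota,\iota'),
\end{equation}
where
\[
I(\iota,\iota')=\sum_{\bu\wedge\bu'\ne\bzero}c_\iota(\bu)\overline{c_{\iota'}(\bu')}\,\hat\nu(q\bu-r\bu').
\]
We shall compare the first sum in \eqref{split} with its counterpart for Lebesgue measure.

\subsection{The Lebesgue variance}

\begin{lemma}\label{lebesgue}
We have $\int_{\T^n}|H|^2\rd\bx\ll(1+\Lambda)^{2-1/n}$.
\end{lemma}

\begin{proof}
By orthogonality and \eqref{coeff},
\begin{equation}\label{cov}
\int_{\T^n}H_\iota\overline{H_{\iota'}}\rd\bx\ll\lambda\lambda'\sum_{\emptyset\ne L\subseteq\{1,\ldots,n\}}\ \prod_{i\in L}t_i.
\end{equation}
Here $t_i$ is the sum of $1/(\varphi(\den u)\varphi(\den u'))$ over all non-zero $u\in W^{-1}\Z$ and $u'\in W'^{-1}\Z$ with
\[
qu=ru',\qquad|u|\le C/\delta_i,\qquad|u'|\le C/\delta_i'.
\]
Write $u=r_1v$ and $u'=q_1v$. Then
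\[
0<|v|\le V:=\frac{C\vartheta_i}{(q_1r_1\delta_i\delta_i')^{1/2}},
\qquad\text{where}\quad
\vartheta_i=\min\Big(\frac{r_1\delta_i}{q_1\delta_i'},\frac{q_1\delta_i'}{r_1\delta_i}\Big)^{1/2}.
\]
As $v$ is an integer combination of $u$ and $u'$, its denominator $m$ is squarefree. For each $m$ there are at most $2Vm$ values of $v$. A prime $p\mid m$ divides at least one of $\den u$ and $\den u'$. If $p\nmid q_1r_1$ then it divides both, and so it divides $W$ and $W'$. Therefore
\begin{equation}\label{ti}
t_i\le2V\,3^{\omega(q_1r_1)}\prod_{p\mid\gcd(W,W')}\Big(1+\frac p{(p-1)^2}\Big)
\ll\frac{\vartheta_i}{(q_1r_1)^{2/5}(\rho_q\delta_i\rho_r\delta_i')^{1/2}}.
\end{equation}

The term of \eqref{cov} with $\#L=n$ is thus
\[
\ll(\lambda+\lambda')(q_1r_1)^{-6/5}\vartheta_1\cdots\vartheta_n.
\]
For fixed $\iota$ and $r$, the sum of $\vartheta_1\cdots\vartheta_n$ over $\bdel'\in\cD$ is bounded. For fixed $q$, the pair $(q_1,r_1)$ determines $r$. By symmetry, these terms contribute $O(\Lambda)$ in total.

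Now let $\#L=b<n$. By \eqref{balanced}, we have $\rho_q\delta_i\ge\rho_q/J\ge\lambda^{1/(n-1/8)}$. So \eqref{ti} gives
\[
t_i\ll t:=(q_1r_1)^{-2/5}(\lambda\lambda')^{-1/(2n-1/4)}.
\]
Define $c>0$ by $1/2+c=n/(2n-1/4)$. Since $n\ge3$,
\[
\lambda\lambda't^{n-1/4}\le\frac{(\lambda\lambda')^{1/2+c}}{(q_1r_1)^{11/10}}
\le\frac{\lambda J'^{-2c}+\lambda'J^{-2c}}{(q_1r_1)^{11/10}}.
\]
By \eqref{summable}, this sums to $O(\Lambda)$ over $\cS^2$. With $\theta=b/(n-1/4)\in(1/n,1)$, H\"older's inequality yields
\[
\sum_{\iota,\iota'\in\cS}\lambda\lambda't^b\ll\Lambda^{2(1-\theta)}\Lambda^\theta\le(1+\Lambda)^{2-1/n}.\qedhere
\]
\end{proof}

\subsection{Parallel frequencies}\label{parallel}

For non-planar $\bk$, let $\Gamma_J(\bk)$ be the sum of $\gamma(a\bk)$ over all non-zero rationals $a$ with squarefree denominator and $|a\bk|\le CJ$.

\begin{lemma}\label{gamma}
For $J,J'\ge1$, we have
\[
\sum_{\bk\text{ \rm non-planar}}\frac{\Gamma_J(\bk)\Gamma_{J'}(\bk)}{|\bk|}\ll(JJ')^{(n-3/4)/2}.
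\]
\end{lemma}

\begin{proof}
For each denominator $m$ there are at most $2CJm/|\bk|$ values of $a$, and for these
\[
\gamma(a\bk)=\prod_{i\le n}\varphi\big(m/\gcd(m,k_i)\big)^{-1}.
\]
Choose three non-zero coordinates of $\bk$, say $k_1,k_2,k_3$. The sum over squarefree $m$ is bounded by an Euler product. Its factor at $p$ is at most $1+p/(p-1)^3$ if $p\nmid k_1k_2k_3$. It is at most $3$ in any case, because $\bk$ is primitive. Hence
\begin{equation}\label{gam1}
\Gamma_J(\bk)\ll3^{\omega(|k_1k_2k_3|)}J/|\bk|\ll J|\bk|^{-3/4}.
\end{equation}

We claim also that
\begin{equation}\label{gam2}
\sum_{\bk\text{ non-planar}}\Gamma_J(\bk)|\bk|^{-7/4}\ll J^{n-7/4}.
\end{equation}
Fix $m$, and consider the $\bk$ with exactly $l\ge3$ non-zero coordinates and $K\le|\bk|<2K$. These contribute only if $K\le CJm$. The sum of $\gcd(m,k)$ over $0<|k|<2K$ is at most $4K$ times the number of divisors of $m$. So the sum over these $\bk$ of the displayed product for $\gamma(a\bk)$ is $O(m^{1/4}(K/m)^l)$. Their contribution to \eqref{gam2} is therefore
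\[
\ll Jm^{5/4-l}K^{l-11/4}.
\]
Summing over dyadic $K\le CJm$ gives $O(J^{l-7/4}m^{-3/2})$. Summing over $m$ and $l$ proves \eqref{gam2}.

By \eqref{gam1} and \eqref{gam2}, the sum in the lemma is $O(J'J^{n-7/4})$. By symmetry it is also $O(JJ'^{n-7/4})$, and we take the geometric mean.
\end{proof}

\begin{lemma}\label{par}
For almost every $g$ such that $\nu$ is transverse, and for all $\cS$,
\[
\sum_\bk\int|G_\bk|^2\rd\nu\ll\int_{\T^n}|H|^2\rd\bx+\Lambda^{1+\beta}.
\]
\end{lemma}

\begin{proof}
The $G_\bk$ are orthogonal on $\T^n$, and $G_\bk$ is a function of $\bk\cdot\bx$ modulo one. By transversality, the planar $\bk$ contribute $O(\int_{\T^n}|H|^2\rd\bx)$.

Let $\bk$ be non-planar. Since $\bk$ is primitive, the vectors $\bu\in W^{-1}\Z^n$ parallel to it are the $a\bk$ with $a\in W^{-1}\Z$. In particular, $qa\in\Z$. Thus
\[
\int|G_\bk|^2\rd\nu=\sum_{\iota,\iota'\in\cS}\sum_{a,b}c_\iota(a\bk)\overline{c_{\iota'}(b\bk)}\,\hat\nu((qa-rb)\bk).
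\]
The terms with $qa=rb$ add up to $\int_{\T^n}|G_\bk|^2\rd\bx$. For the others, put $\tau=1/(1-\beta)\in(1,2)$ and
\[
B(\bk)=\Big(\sum_{h\in\Z\setminus\{0\}}|\hat\nu(h\bk)|^\tau\Big)^{1/\tau}.
\]
Hypothesis $F(2)$ and Jensen's inequality give $\E B(\bk)\ll1/|\bk|$.

Fix $\bk,a,b,\bdel$ and $\bdel'$. Define $f:\Z\to[0,\infty)$ by $f(qa)=\lambda_{(q,\bdel)}$ whenever $(q,\bdel)\in\cS$ and $qa\in\Z$, and by $f=0$ elsewhere. Define $f'$ similarly, using $b$ and $\bdel'$. With $\tau_1=2/(1+\beta)$, we have $1/\tau+2/\tau_1=2$. By \eqref{balanced},
\[
\|f\|_{\tau_1}\le\|f\|_\infty^{(1-\beta)/2}\|f\|_1^{(1+\beta)/2}\le J^{-(n-1/4)/2}\Lambda^{(1+\beta)/2}.
\]
Young's convolution inequality now gives
\[
\sum_{x\ne y}f(x)f'(y)|\hat\nu((x-y)\bk)|\le B(\bk)(JJ')^{-(n-1/4)/2}\Lambda^{1+\beta}.
\]
By \eqref{coeff}, the terms with $qa\ne rb$ therefore contribute $O(Z\Lambda^{1+\beta})$ in total, where
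\[
Z=\sum_{\bdel,\bdel'\in\cD}(JJ')^{-(n-1/4)/2}\sum_{\bk\text{ non-planar}}\Gamma_J(\bk)\Gamma_{J'}(\bk)B(\bk).
\]
This does not involve $\cS$. By Lemma \ref{gamma} and \eqref{summable},
\[
\E Z\ll\sum_{\bdel,\bdel'\in\cD}(JJ')^{-1/4}<\infty.\qedhere
\]
\end{proof}

\subsection{Linearly independent frequencies}\label{independent}

We begin with a lattice point estimate.

\begin{lemma}\label{wedge}
For $X,X'\ge1$, we have
\[
\sum\frac{|\bj||\bj'|}{|\bj\wedge\bj'|^2}\ll(XX')^{n-1}\log(2XX'),
\]
where the sum is over linearly independent $\bj,\bj'\in\Z^n$ with $|\bj|\le X$ and $|\bj'|\le X'$.
\end{lemma}

\begin{proof}
We count the pairs with $|\bj\wedge\bj'|\le D$. By symmetry, assume that $|j_1|=\max_i|j_i|$. There are $O(XX')$ choices of $(j_1,j_1')$. Let $m=\gcd(j_1,j_1')$. The minors $j_1j_i'-j_ij_1'$ are multiples of $m$, and they are not all zero, so $m\le D$.

For each $i\ge2$, there are $O(D/m)$ possible values of the minor. Each value fixes $j_i$ modulo $j_1/m$, leaving $O(m)$ choices, and then determines $j_i'$. So there are $O(XX'D^{n-1})$ pairs. As $n\ge3$, summing over dyadic $D\le2XX'$ gives the result.
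\end{proof}

\begin{lemma}\label{ind}
Almost surely, for all $\cS$,
\[
\sum_{\iota,\iota'\in\cS}|I(\iota,\iota')|\ll\Lambda+\Lambda^{2-\alpha/4}.
\]
\end{lemma}

\begin{proof}
Put $\bj=W\bu$, $\bj'=W'\bu'$ and $\bxi=q\bu-r\bu'$. Taking the exterior product of $\bxi$ with $\bj'$ and with $\bj$, and multiplying the resulting inequalities, we find that
\begin{equation}\label{lower}
|\bxi|^2\ge\frac{qr}{WW'}\cdot\frac{|\bj\wedge\bj'|^2}{|\bj||\bj'|}.
\end{equation}

\emph{The range $qr\le(JJ')^A$.} Here $WW'\le T:=(JJ')^{1/(8n)}$, by \eqref{Wsize}. Two representations of the same $\bxi$ differ by a pair $(\bv,\bv')$ with $q_1\bv=r_1\bv'$. Then
\[
WW'(\bv,\bv')=(r_1\bz,q_1\bz),\qquad\bz\in\Z^n,\qquad|\bz|\le2CT\Big(\frac{JJ'}{q_1r_1}\Big)^{1/2}.
\]
So each $\bxi$ has $O(T^nM(q,r))$ representations, where
\[
M(q,r)=1+\Big(\frac{JJ'}{q_1r_1}\Big)^{n/2}.
\]
By \eqref{orth}, \eqref{lower} and Lemma \ref{wedge},
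\[
\E|I(\iota,\iota')|^2\ll(\lambda\lambda')^2\,T^nM(q,r)\,\frac T{qr}\,(TJJ')^{n-1}\log(2JJ').
\]
Using \eqref{balanced} and $T^{2n}=(JJ')^{1/4}$, we obtain
\begin{equation}\label{entry}
\frac{\E|I(\iota,\iota')|^2}{\lambda\lambda'}\ll\frac{\log(2JJ')}{(JJ')^{5/8}}\cdot\frac{M(q,r)}{qr}.
\end{equation}

Fix $\bdel,\bdel'$ and dyadic ranges $Q\le q<2Q$, $R\le r<2R$. Admissibility gives $QR\gg(JJ')^{n-1/4}$. Each pair $(q_1,r_1)$ arises from $O(\sqrt{QR})$ pairs $(q,r)$, and $\sum(q_1r_1)^{-n/2}$ converges. Hence, on this block,
\[
\sum_{q,r}\frac{M(q,r)}{qr}\ll1+\frac{(JJ')^{n/2}}{\sqrt{QR}}\ll(JJ')^{1/8}.
\]
There are $O(\log^2(2JJ'))$ blocks. The sum of \eqref{entry} over all admissible pairs in this range is therefore
\[
\ll\sum_{\bdel,\bdel'\in\cD}\frac{\log^3(2JJ')}{(JJ')^{1/2}}<\infty.
\]
So the corresponding sum of $|I(\iota,\iota')|^2/(\lambda\lambda')$ is almost surely finite. By Cauchy--Schwarz, these pairs contribute $O(\Lambda)$ for every $\cS$.

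\smallskip
\emph{The range $qr>(JJ')^A$.} Now $P=JJ'WW'$ satisfies $P^{n+2}\le(qr)^{\alpha/8}$. The sum $I(\iota,\iota')$ has $O(P^n)$ terms, and $|\bxi|\gg\sqrt{qr}/P$ by \eqref{lower}.

In case (b), Minkowski's inequality gives
\[
\frac{\E|I(\iota,\iota')|^2}{\lambda\lambda'}\ll\lambda\lambda'P^{2n+4}(qr)^{-1-\alpha}\le\lambda\lambda'(qr)^{-1-\alpha/2}.
\]
This is summable over all pairs of indices, and we conclude as before.

In case (a), we have $I(\iota,\iota')\ll\lambda\lambda'(qr)^{-\alpha/4}$. The sum of $\lambda_\iota q^{-2}$ over all indices is finite, so H\"older's inequality gives
\[
\sum_{\iota\in\cS}\lambda_\iota q^{-\alpha/4}\ll\Lambda^{1-\alpha/8}.
\]
These pairs thus contribute $O(\Lambda^{2-\alpha/4})$.
\end{proof}

\subsection{Completing the proof of Theorem \ref{variance}}

Insert Lemmas \ref{lebesgue}, \ref{par} and \ref{ind} into \eqref{split}. For almost every $g$ such that $\nu$ is transverse, this gives
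\[
\int|H|^2\rd\nu\ll(1+\Lambda)^{2-1/n}+\Lambda^{1+\beta}+\Lambda^{2-\alpha/4}\ll(1+\Lambda)^{2-\kappa},
\]
uniformly in $\cS$. \qed

\section{Two counterexamples}\label{examples}

\begin{proof}[Proof of Theorem \ref{fractal}(iii)]
Fix $s<s'<1$ and a rapidly increasing sequence of integers $M_k$. The set
\[
K=\{t\in[0,1]:\|M_kt\|\le M_k^{1-1/s'}\text{ for all }k\}
\]
has Hausdorff dimension $s'$; see \cite[Example 4.7]{Fal}. By Frostman's lemma, $K\times\{0\}^{n-1}$ supports a probability measure $\mu$ of finite $s$-energy.

Any similar copy of this set has the form $\{\by+t\bv:t\in K\}$ with $\bv\ne\bzero$, say $v_1\ne0$. Put $B_k=M_k^{(1/s'-1)/3}$. By Minkowski's linear forms theorem, there is a non-zero $(m,q,a)\in\Z^3$ with
\[
|m|\le B_k^2,\qquad|q-mM_k/v_1|\le B_k^{-1},\qquad|qy_1-a|\le B_k^{-1}.
\]
For large $k$ we have $m\ne0$, and hence $q_k:=|q|\to\infty$. For every $t\in K$,
\[
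\|q_k(y_1+tv_1)\|\le\|qy_1\|+|qv_1-mM_k|+\|mM_kt\|\le(2+|v_1|)/B_k.
\]
Pass to a sparse subsequence of large $k$. Put $\psi(q_k)=B_k^{-1/2}$ along it, and $\psi=0$ elsewhere. The third series in \eqref{series} converges, yet the whole copy lies in $\cW_n^\times(\psi)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
For $K=2,4,8,\ldots$, Dirichlet's theorem gives $q_K\le K^2$ with $\|q_K\sqrt2\|<K^{-2}$. Clearly $q_K\to\infty$. Let $\psi(q)$ be the largest value of $2K^{-2}$ for which $q=mq_K$ with $1\le m\le K$, and let $\psi(q)=0$ if there is no such $K$. Then
\[
\sum_q\psi(q)(\log q)^{n-1}\ll\sum_KK^{-1}(\log K)^{n-1}<\infty.
\]
Let $x_2=x_1+\sqrt2$. For each $K$, there exists $1\le m\le K$ such that $q=mq_K$ satisfies $\|qx_1\|<1/K$. Then $\|qx_2\|<2/K$, so $\prod_i\|qx_i\|<\psi(q)$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{decay}}\label{appdecay}

(i) At a non-degenerate point, $\cM$ has finite type. By \cite[Chapter VIII, \S3.2, Theorem 2]{Ste}, a smooth, compactly supported measure on a manifold of finite type satisfies $\hat\mu(\bxi)\ll|\bxi|^{-\alpha}$ for some $\alpha>0$. This bound is invariant under rigid motions, which gives (a).

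For the average bound, choose coordinates in which $\cM$ is locally the graph of a smooth map $\Phi$ over a small ball about the origin in $\R^d$, with $D\Phi(\bzero)=0$. Let $\bx=(\bv,\Phi(\bv))$ and $\bx'=(\bv',\Phi(\bv'))$, and put
\[
L=\int_0^1D\Phi(\bv+t(\bv'-\bv))\rd t,\qquad\bz=(I+L^{T}L)^{1/2}(\bv'-\bv).
\]
Then $|\bz|=|\bx'-\bx|$. If the ball is small, the derivative of $\bv'\mapsto\bz$ is within $1/2$ of the identity, so this map is a diffeomorphism onto its image. It sends $\mu$ to a measure $a_\bx(\bz)\rd\bz$. The functions $a_\bx$ are smooth and supported in a fixed ball, and their derivatives are bounded uniformly for $\bx$ in the support of $\mu$.

For $\boldsymbol\theta\in S^{n-1}$, let $\boldsymbol\theta'$ denote its first $d$ coordinates. Using normalised measure on the sphere, rotation invariance gives
\[
\E|\hat\nu(\bxi)|^2=\int\!\!\int_{S^{n-1}}\hat a_\bx(|\bxi|\boldsymbol\theta')\rd\boldsymbol\theta\rd\mu(\bx)
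\ll\int_{S^{n-1}}(1+|\bxi||\boldsymbol\theta'|)^{-d-1}\rd\boldsymbol\theta.
\]
The set where $|\boldsymbol\theta'|\le t$ has measure $O(t^d)$, so this is $O(|\bxi|^{-d})$.

(ii) For $0<s<n$, the $s$-energy is a constant multiple of $\int|\hat\mu(\bz)|^2|\bz|^{s-n}\rd\bz$; see \cite[Theorem 3.10]{Mat}. The random vector $U^T\bxi$ lies in an annulus $|\bz|\asymp|\bxi|$, where it has density $O(|\bxi|^{-n})$. Hence
\[
\E|\hat\nu(\bxi)|^2\ll|\bxi|^{-n}\int_{|\bz|\asymp|\bxi|}|\hat\mu(\bz)|^2\rd\bz\ll|\bxi|^{-s}.
\]

\section{Proof of Lemma \ref{weights}}\label{appweights}

Put
\[
P(\bx)=\prod_{i\le n}\Big(\frac{\sin^2\pi x_i}{x_i^2}+\frac{\cos^2\pi x_i}{(x_i-1/2)^2}\Big).
\]
Then $P(\bx)\asymp\prod_i(1+x_i^2)^{-1}$, and $\hat P$ has compact support. Choose $h^\pm\in C_c^\infty(\R^n)$ with
\[
h^-\le1_{(-1,1)^n},\qquad h^+\ge1_{[-1-\eps,1+\eps]^n},\qquad\int h^\pm=2^n+O_n(\eps).
\]
Functions with compactly supported Fourier transform are dense in the Schwartz space. So there are real functions $h_1^\pm$ of this kind with $|h^\pm-h_1^\pm|\le\eps P$. The functions $w^\pm=h_1^\pm\pm\eps P$ have the required properties.

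\end{document}
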